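# Low Rank Representations of Symmetric Polynomials and Counting Contingency Tables in Single Exponential Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the number of $m\times n$ contingency tables with arbitrary row and column sums, given in binary, in $2^{O(m+n)}$ arithmetic operations. The same algorithm computes Kostka numbers, Littlewood–Richardson coefficients, and all weight and tensor product multiplicities of a classical Lie algebra of rank $n$ in $2^{O(n)}$ operations. Under the Exponential Time Hypothesis, the bounds for tables, Kostka numbers and Littlewood–Richardson coefficients are optimal up to the constant in the exponent. Combining the algorithm with a low rank approximation, we obtain a deterministic fully polynomial time approximation scheme for tables with smooth margins.

## 1. Introduction and main results

**(1.1) Contingency tables.** Let $r=(r_1,\dots,r_m)$ and $c=(c_1,\dots,c_n)$ be positive integer vectors with the same sum $N\ge 2$. We write $\#(r,c)$ for the number of non-negative integer matrices with row sums $r$ and column sums $c$. These matrices are the integer points of a transportation polytope of dimension $(m-1)(n-1)$.

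Computing $\#(r,c)$ is $\#P$-hard even for $m=2$ [D+97], so much of the effort has gone into approximation. Barvinok [Ba05] approached the problem through random permanents and low rank approximations of symmetric polynomials. Randomized approximation has recently been settled for all margins [Op26], see also [CL26].

For exact counting, the question is how the complexity depends on the size of the table. When $m$ and $n$ are fixed, the time is polynomial in $\log N$ [Ba94]. For $n\times n$ tables, one can sum over the vertices of the polytope [DS03] or evaluate iterated residues indexed by permutations [B+04], cf. [BP03]. There can be $n!$ vertices or more, and the best bound we can extract from these methods is $2^{O(n\log n)}(\log N)^{O(1)}$. Dynamic programming takes $N^{O(n)}$ time. We obtain a single exponential bound.

**(1.2) Theorem.** *There is a deterministic algorithm which computes $\#(r,c)$ in $2^{O(m+n)}$ arithmetic operations on integers with $(m+n)^{O(1)}\log N$ bits. The number of symmetric non-negative integer $n\times n$ matrices with prescribed row sums can be computed within the same bounds, with $m=n$.*

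The number $\#(kr,kc)$ is a polynomial in $k$ of degree $(m-1)(n-1)$. By interpolation, we get the Ehrhart polynomial and the volume of any integer transportation polytope in $2^{O(m+n)}\log^2N$ time. For the Birkhoff polytope, of dimension $(n-1)^2$, the time is $2^{O(n)}$.

**(1.3) Symmetric polynomials and multiplicities.** The number $\#(r,c)$ is a coefficient of a product of complete symmetric polynomials. Its relatives are the Kostka numbers $K_{\lambda\mu}$, which are the coefficients of Schur polynomials, and the Littlewood–Richardson coefficients $c^\nu_{\lambda\mu}$. These are the weight and tensor product multiplicities of $\mathfrak{gl}_n$.

Both are $\#P$-hard to compute [Na06], and both can be computed in polynomial time when the rank is fixed. The algorithms either count integer points in polytopes of dimension $\Theta(n^2)$ [DM06], or sum partition functions over a Weyl group of order at least $n!$ [B+06], [Co05]. Our method performs this summation within the single exponential bound.

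**(1.4) Theorem.** *Let $\mathfrak g$ be one of $\mathfrak{gl}_n$, $\mathfrak{so}_{2n+1}$, $\mathfrak{sp}_{2n}$, $\mathfrak{so}_{2n}$. Let $V_\lambda$ denote its irreducible representation with highest weight $\lambda$. Suppose that the standard coordinates of $\lambda,\mu,\nu$ do not exceed $N\geq 2$ in absolute value. Then the multiplicity of the weight $\mu$ in $V_\lambda$ and the multiplicity of $V_\nu$ in $V_\lambda\otimes V_\mu$ can be computed in $2^{O(n)}$ arithmetic operations on integers with $n^{O(1)}\log N$ bits.*

We prove Theorems 1.2 and 1.4 in Section 3. In Section 4, we adapt the hardness arguments of [D+97] and [Na06] to show that the exponent has the right order.

**(1.5) Theorem.** *Assume the Exponential Time Hypothesis, and let $\ell$ denote the length of the input.*

1. *The number of $2\times n$ contingency tables, the Kostka numbers of $\mathfrak{gl}_n$, and the Littlewood–Richardson coefficients of $\mathfrak{gl}_n$ cannot be computed in $2^{o(n)}\ell^{O(1)}$ time.*
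2. *The number of $n\times n$ contingency tables with prescribed upper bounds on the entries cannot be computed in $2^{o(n^2)}\ell^{O(1)}$ time.*

Inclusion-exclusion over the cells reduces the problem of Part (2) to $2^{n^2}$ applications of Theorem 1.2. Thus, under the hypothesis, the exponent is linear in the number of rows and columns for ordinary tables, and linear in the number of cells for square tables with bounds.

**(1.6) Approximate counting.** A deterministic fully polynomial time approximation scheme is known when the number of rows is fixed [G+11]; see [LM26] for a recent account of deterministic bounds. Theorem 1.2 allows us to treat a class of margins in which both dimensions grow.

Following Barvinok and Hartigan [BH12], we define the *typical matrix* $Z=(\zeta_{ij})$ as the maximum point of
$$g(X)=\sum_{i,j}\bigl((x_{ij}+1)\ln(x_{ij}+1)-x_{ij}\ln x_{ij}\bigr)$$
on the transportation polytope. For $0<\delta<1$, the margins are *$\delta$-smooth* if $m\ge\delta n$, $n\ge\delta m$, and
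$$\delta\tau\le\zeta_{ij}\le\tau\quad\text{for all } i,j \text{ and some } \tau\ge\delta .$$
For such margins, the asymptotic formula of [BH12] has relative error $\epsilon$ once $m+n$ exceeds a power of $1/\epsilon$. We remove this restriction on the accuracy.

**(1.7) Theorem.** *Fix $0<\delta<1$. There is a deterministic algorithm which, given $\delta$-smooth margins and $0<\epsilon<1$, approximates $\#(r,c)$ within relative error $\epsilon$ in time polynomial in $m+n$, $\log N$ and $1/\epsilon$.*

We prove Theorem 1.7 in Section 5. We do not obtain such a scheme for arbitrary margins. The constants in our exponents are large, and we make no claim of practical efficiency.

**(1.8) The method.** Each of our numbers is an iterated residue in $n$ variables. As we take the residues, the variables merge into clusters. A cluster acts on the rest of the integrand as a differential operator of order at most $\binom n2$, and such an operator can have $2^{\Theta(n\log n)}$ coefficients. However, it is only ever applied to functions that are *symmetric* in the variables of the cluster. The symmetric polynomials of degree at most $\binom n2$ form a space of dimension $2^{O(n)}$, so dynamic programming over subsets becomes possible.

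The use of iterated residues for these problems is due to Baldoni, Beck, Cochet, De Loera, Pixton and Vergne, among others [BP03], [B+04], [B+06]. Merging two clusters by a single residue is akin to Paradan's wall crossing formula, in the form given by Boysal and Vergne [BV09]. It also resembles the Lie bracket used by Gross, Joyce and Tanaka for quiver moduli [G+22]. The idea of counting tables by compressing symmetric polynomials comes from [Ba05].

## 2. Preliminaries: iterated residues and cluster operators

Let $R$ be a finite-dimensional commutative algebra over $\mathbb Q$. Let $\mathcal F$ be the ring of Laurent series
$$f(t)=\sum_{k\le k_0}f_kt^k,\qquad f_k\in R,$$
that converge for $|t|>2$. We write $f_+=\sum_{k\ge0}f_kt^k$ for the polynomial part, and $\operatorname{res}f=f_{-1}$. All contour integrals include the factor $1/2\pi\mathbf i$. For $f_1,\dots,f_n\in\mathcal F$, our goal is to compute
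$$I(f_1,\dots,f_n)=\oint\!\cdots\!\oint\frac{f_1(t_1)\cdots f_n(t_n)}{\prod_{i<j}(t_i-t_j)}\,dt_1\cdots dt_n$$
over circles $|t_1|>\dots>|t_n|>2$.

**(2.1) Lemma.** *Let $f\in\mathcal F$. Let $g$ be a rational function which vanishes at infinity and has all its poles inside a circle $|t|=\varrho>2$. Then the integral of $fg$ over this circle is the sum of the residues of $f_+g$ at the poles of $g$.*

*Proof.* The function $(f-f_+)g$ is holomorphic for $|t|\ge\varrho$ and is $O(t^{-2})$ at infinity. Hence its integral is $0$. ∎

**(2.2) Cluster operators.** Let $S\subset[n]=\{1,\dots,n\}$ be non-empty. A *cluster operator* on $S$ acts on functions $g$ of the variables $t_i$, $i\in S$, holomorphic near the point $(t,\dots,t)$, by a finite sum
$$(Dg)(t)=\sum_\alpha a_\alpha(t)\,\frac{(\partial^\alpha g)(t,\dots,t)}{\alpha!},\qquad a_\alpha\in\mathcal F.\tag{2.2.1}$$
Its *order* is the largest $|\alpha|$ with $a_\alpha\ne0$. We denote by $D^+$ the operator with the coefficients $(a_\alpha)_+$. If $D$ and $D'$ are operators on disjoint sets, then $(D\otimes D')g\,(u,t)$ is obtained by applying $D$ at $u$ in the first group of variables and $D'$ at $t$ in the second.

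We define operators $D_S$ recursively. Let $D_{\{i\}}g=f_ig$. For $|S|\ge2$, a *splitting* of $S$ is a decomposition $S=A\sqcup B$ such that $B$ contains the largest element of $S$ and $A$ contains the second largest. Let $\operatorname{sgn}(A,B)=(-1)^k$, where $k$ is the number of pairs $(i,j)\in A\times B$ with $i>j$. We set
$$(D_Sg)(t)=\sum_{(A,B)}\operatorname{sgn}(A,B)\operatorname*{Res}_{u=t}\ (D_A^+\otimes D_B)\!\left[\frac{g}{\prod_{i\in A,\,j\in B}(t_i-t_j)}\right](u,t),\tag{2.2.2}$$
where the sum is over all splittings of $S$.

**(2.3) Lemma.** *Each $D_S$ is a cluster operator of order at most $\binom{|S|}2$, and*
$$I(f_1,\dots,f_n)=\operatorname{res}\,(D_{[n]}1).$$

*Proof.* We prove the first statement by induction on $|S|$. By the Leibniz rule, the expression under the residue in (2.2.2) is a sum of terms
$$a(u)\,b(t)\,(\partial^\beta g)(u,\dots,u,t,\dots,t)\,(u-t)^{-|A||B|-k},$$
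where $a,b\in\mathcal F$ and $|\beta|+k\le\binom{|A|}2+\binom{|B|}2$. Taking the residue amounts to differentiating $|A||B|+k-1$ times in $u$. The result has the form (2.2.1), with order at most $\binom{|A|}2+\binom{|B|}2+|A||B|=\binom{|S|}2$.

Let $\Pi_k$ be the set of partitions $\pi=(S_k,\dots,S_n)$ of $[n]$ with $j\in S_j$ for $j=k,\dots,n$. Let $G_\pi$ be the product of $(t_i-t_j)^{-1}$ over all pairs $i<j$ lying in different blocks of $\pi$. We claim that integration over $t_1,\dots,t_{k-1}$ turns the integrand of $I$ into
$$\sum_{\pi\in\Pi_k}(D_{S_k}\otimes\dots\otimes D_{S_n})\,G_\pi\,(t_k,\dots,t_n).\tag{2.3.1}$$
For $k=1$ this holds by definition, and the case $k=n$ gives the lemma.

Assume (2.3.1) for some $k<n$ and fix $t_{k+1},\dots,t_n$. The term of $\pi$ has the form $\sum_\alpha a_\alpha(t_k)g_\alpha(t_k)$, where $a_\alpha$ are the coefficients of $D_{S_k}$. Each $g_\alpha$ is rational, with poles among $t_{k+1},\dots,t_n$. It vanishes at infinity, because every derivative of $G_\pi$ is a combination of products of negative powers of differences, and every such product involves $t_k-t_n$. By Lemma 2.1, integrating over $t_k$ amounts to replacing $D_{S_k}$ by $D_{S_k}^+$ and summing the residues at $t_k=t_j$ over $j>k$.

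Given $\pi$ and $j$, we merge $A=S_k$ and $B=S_j$ into one block $S$ and obtain $\pi'\in\Pi_{k+1}$. The two largest elements of $S$ are $k<j$. Hence the pairs $(\pi,j)$ correspond bijectively to the partitions $\pi'\in\Pi_{k+1}$ equipped with a splitting of the block containing $k$. Moreover,
$$G_\pi=\operatorname{sgn}(A,B)\,\frac{G_{\pi'}}{\prod_{i\in A,\,l\in B}(t_i-t_l)} .$$
The function $G_{\pi'}$ is holomorphic near the point where it is evaluated, since $t_{k+1},\dots,t_n$ are distinct. Summing over the splittings and using (2.2.2), we get (2.3.1) for $k+1$. ∎

## 3. Low rank representations and exact counting

**(3.1) Restriction to symmetric polynomials.** Let $d=\binom n2$. We write $p_k(y)=\sum_iy_i^k$, and $p_\lambda=\prod_kp_{\lambda_k}$ for a partition $\lambda$, so that $p_\emptyset=1$. If $a_\alpha$ are the coefficients of $D_S$, we define
$$\Lambda(S,\lambda)=\sum_\alpha a_\alpha\cdot\bigl(\text{the coefficient of }y^\alpha\text{ in }p_\lambda(y_i:\ i\in S)\bigr)\ \in\mathcal F .$$
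By Lemma 2.3, we have $\Lambda(S,\lambda)=0$ for $|\lambda|>d$, and
$$I(f_1,\dots,f_n)=\operatorname{res}\Lambda([n],\emptyset).$$
Also, $\Lambda(\{i\},\emptyset)=f_i$ and $\Lambda(\{i\},\lambda)=0$ for $\lambda\neq\emptyset$. We show that these series satisfy a closed recurrence.

For positive integers $a,b$, let $P_1,P_2,\dots$ and $Q_1,Q_2,\dots$ be indeterminates, and let $P_0=a$, $Q_0=b$. We define rational numbers $C^\lambda_{\mu\nu}(a,b)$ by
$$\prod_{k\in\lambda}\Bigl(Q_k+\sum_{l=0}^k\binom klP_l\Bigr)\cdot\exp\Bigl\{\sum_{k\ge1}\frac1k\sum_{l=0}^k(-1)^l\binom klP_lQ_{k-l}\Bigr\}=\sum_{\mu,\nu}C^\lambda_{\mu\nu}(a,b)\,P_\mu Q_\nu.\tag{3.1.1}$$
Here the product is over the parts of $\lambda$, and $P_\mu=\prod_kP_{\mu_k}$, $Q_\nu=\prod_kQ_{\nu_k}$.

**(3.2) Lemma.** *For $|S|\ge2$ we have*
$$\Lambda(S,\lambda)=\sum_{(A,B)}\operatorname{sgn}(A,B)\sum_{|\mu|,|\nu|\le d}\frac{C^\lambda_{\mu\nu}(|A|,|B|)}{j!}\ \Bigl(\frac{d^j}{dt^j}\Lambda(A,\mu)_+\Bigr)\,\Lambda(B,\nu),\tag{3.2.1}$$
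*where $j=|A||B|+|\mu|+|\nu|-|\lambda|-1$ and the terms with $j<0$ are omitted.*

*Proof.* Fix $t$ and let $g=p_\lambda(t_i-t:\ i\in S)$. Then $(D_Sg)(t)$ is the value of $\Lambda(S,\lambda)$ at $t$. In (2.2.2) we substitute
$$u=t+w,\qquad t_i=u+y_i\ \text{ for } i\in A,\qquad t_i=t+y_i\ \text{ for } i\in B.$$
The function in brackets becomes
$$p_\lambda(w+y_A,\ y_B)\prod_{i\in A,\,i'\in B}(w+y_i-y_{i'})^{-1}.$$
We expand it in powers of $y$. For $w=1$, the binomial formula and the series for $\ln(1+z)$ give the left hand side of (3.1.1), with $P_k=p_k(y_A)$ and $Q_k=p_k(y_B)$. By homogeneity, for general $w$ the expansion is
$$\sum_{\mu,\nu}C^\lambda_{\mu\nu}(|A|,|B|)\,p_\mu(y_A)\,p_\nu(y_B)\,w^{-j-1}.$$
The operator $D_A^+\otimes D_B$ replaces $p_\mu(y_A)$ by the value of $\Lambda(A,\mu)_+$ at $t+w$, and $p_\nu(y_B)$ by the value of $\Lambda(B,\nu)$ at $t$. Taking the residue at $w=0$, we get (3.2.1). ∎

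An integer $k$ has at most $\exp\{\pi\sqrt{2k/3}\}$ partitions, so there are $2^{O(n)}$ partitions of size at most $2d$. We compute the required constants $C^\lambda_{\mu\nu}$ in $2^{O(n)}$ time by expanding (3.1.1) up to weighted degree $2d$, where $P_k$ and $Q_k$ have weight $k$. Their numerators and their common denominator have $n^{O(1)}$ bits. There are at most $3^n$ pairs $(A,B)$ in all, and $j\le3d$.

Thus (3.2.1) evaluates $I(f_1,\dots,f_n)$ with $2^{O(n)}$ additions, multiplications, differentiations and extractions of polynomial parts in $\mathcal F$. It remains to carry out these operations on series whose degrees are exponential in the length of the input.

**(3.3) Proposition.** *Let $\kappa\in\{0,1\}$. Let $q(x)=1$ if $\kappa=0$, and let $q(x)$ be one of $1$, $1-x$, $1-x^2$ if $\kappa=1$. For $a=1,\dots,n$, let $l_a,l'_a,e_a\in\frac12\mathbb Z$ be numbers of absolute value at most $M\ge2$, such that $l_a+l'_b+e_i\in\mathbb Z$ for all $a,b,i$. Let $U$ be an $n\times n$ matrix whose $(i,a)$ entry is a combination of $x_i^{l_a}$ and $x_i^{-l_a}$ with coefficients in $\{0,\pm1\}$. Let $V$ be a matrix of the same kind with the exponents $l'_a$. Then the constant term of*
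$$\frac{\det U\,\det V\,\prod_ix_i^{e_i}}{\prod_iq(x_i)\,\prod_{i<j}(1-x_i/x_j)(1-\kappa x_ix_j)},\tag{3.3.1}$$
*expanded in the domain $0<|x_1|<\dots<|x_n|<1$, can be computed in $2^{O(n)}$ arithmetic operations on integers with $n^{O(1)}\log M$ bits.*

*Proof.* Let
$$t=x^{-1}+\kappa x\quad\text{and}\quad\omega=x^{-1}-\kappa x.$$
We regard $x$ as the function of $t$ that vanishes at infinity. Then $x$, $x^{-1}$ and $\omega^{-1}$ belong to $\mathcal F$. We have
$$t_i-t_j=x_i^{-1}(1-x_i/x_j)(1-\kappa x_ix_j)\quad\text{and}\quad dx/x=-dt/\omega,$$
and the substitution reverses the orientation of the contours.

Let $R$ be the even part of the exterior algebra on generators $\xi_1,\dots,\xi_n,\eta_1,\dots,\eta_n$. It is commutative, of dimension less than $4^n$. Let $e_i'=e_i-n+i$ and
$$f_i=\Bigl(\sum_aU_{ia}\xi_a\Bigr)\Bigl(\sum_bV_{ib}\eta_b\Bigr)\frac{x^{e'_i}}{q(x)\,\omega},$$
where we write $x$ for $x_i$. Only integer powers of $x$ occur in $f_i$. The product over $i$ of the expressions in parentheses is $\det U\det V\cdot\xi_1\eta_1\cdots\xi_n\eta_n$. Hence the constant term of (3.3.1) is the coefficient of $\xi_1\eta_1\cdots\xi_n\eta_n$ in $I(f_1,\dots,f_n)$.

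Let $\mathcal E_s$ be the set of integers that are sums of at most $3s$ of the numbers $\pm l_a,\pm l'_a,\pm e'_a$, with repetitions allowed. This set is symmetric and contains $0$. For $s\le n$, it has at most $\binom{9n}{3n}=2^{O(n)}$ elements. Let $\mathcal C(s,h)$ be the set of series
$$\omega^{-h}\sum_Ec_Ex^E,\qquad c_E\in R,$$
where $E$ ranges over the integers within distance $h$ of $\mathcal E_s$. We store such a series as the list of pairs $(E,c_E)$, and check the required operations in turn.

*Products.* We have $f_i\in\mathcal C(1,2)$, because for $\kappa=1$ we have $(1-x)^{-1}=(1+x^{-1})/\omega$ and $(1-x^2)^{-1}=x^{-1}/\omega$. Multiplying the numerator by $\omega$ shows that $\mathcal C(s,h)\subset\mathcal C(s,h+1)$. Also, $\mathcal C(s,h)\,\mathcal C(s',h')\subset\mathcal C(s+s',h+h')$.

*Derivatives.* The formula
$$\frac d{dt}\bigl(x^E\omega^{-h}\bigr)=-x^E(E\omega+ht)\,\omega^{-h-2}$$
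shows that differentiation maps $\mathcal C(s,h)$ into $\mathcal C(s,h+2)$.

*Polynomial parts.* We claim that $f\mapsto f_+$ preserves $\mathcal C(s,h)$. It suffices to consider $f=x^E\omega^{-h}$. If $\kappa=0$, then $f$ is a power of $t$, which is either kept or deleted. Let $\kappa=1$ and write
$$f=x^{E+h}(1-x^2)^{-h}=\sum_k\phi_kx^k.$$
Each $\phi_k$ is either $0$ or a binomial coefficient with lower index $h-1$. If $E+h>0$, then $f_+=0$. Otherwise, let $f^{>}=\sum_{k>0}\phi_kx^k$ and $f^{\le}=f-f^{>}$. Comparing the two sides of
$$\omega^hf^{>}=x^E-\omega^hf^{\le},$$
we see that $\omega^hf^{>}$ is a Laurent polynomial with exponents between $1-h$ and $h$. We compute it from $\phi_1,\dots,\phi_{2h}$, and thus represent $f^{\le}$ in $\mathcal C(s,h)$. Now
$$f_+=f^{\le}(x)+f^{\le}(x^{-1})-\phi_0,$$
since the right hand side is a polynomial in $x+x^{-1}$ that differs from $f$ by $O(x)$. The substitution $x\mapsto x^{-1}$ changes the sign of $\omega$, so the claim follows.

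By (3.2.1) and induction, for $|S|=s$ we have
$$\Lambda(S,\lambda)\in\mathcal C\bigl(s,\ 2s+6d(s-1)\bigr).$$
Therefore every series is stored as $2^{O(n)}$ rational numbers, and every operation on series takes $2^{O(n)}$ arithmetic operations. At the end, $\operatorname{res}(x^E\omega^{-h})$ is the constant term of $x^E\omega^{1-h}$, which is again $0$ or a binomial coefficient.

To bound the numbers, let $W=2^{n^{O(1)}}$ be a common denominator of the constants in (3.2.1). Then $W^{s-1}\Lambda(S,\lambda)$ has integer coordinates. Define the norm of a stored series as the sum of the absolute values of its coordinates. This norm is submultiplicative, and the linear operations in (3.2.1) together multiply it by at most some $W'=M^{n^{O(1)}}$. We choose $W'$ to bound the norms of the $f_i$ as well. By induction, the norm of $\Lambda(S,\lambda)$ is at most $(W')^{2s-1}$. ∎

*Proof of Theorem 1.2.* The number $\#(r,c)$ is the constant term of
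$$\prod_{i=1}^mx_i^{-r_i}\prod_{j=1}^nx_{m+j}^{c_j}\prod_{i,j}\bigl(1-x_i/x_{m+j}\bigr)^{-1}.$$
We multiply the numerator and the denominator by the factors $1-x_i/x_j$ with $i<j\le m$ or $m<i<j$. Up to a monomial, their product is the determinant of a block diagonal matrix $U$ with two Vandermonde blocks. We apply Proposition 3.3 with $m+n$ variables, $\kappa=0$ and $V$ the identity matrix.

The number of symmetric matrices with row sums $r$ is the constant term of
$$\prod_ix_i^{-r_i}(1-x_i)^{-1}\prod_{i<j}(1-x_ix_j)^{-1}.$$
Here we take $\kappa=1$, $q=1-x$, a Vandermonde matrix $U$, and the identity matrix $V$. ∎

*Proof of Theorem 1.4.* We use the Weyl character and denominator formulas, see Lecture 24 of [FH91]. Let $\rho$ be half the sum of the positive roots, and let $A_\gamma=\sum_w\operatorname{sgn}(w)\,x^{w\gamma}$, where $w$ ranges over the Weyl group. The character of $V_\lambda$ is $A_{\lambda+\rho}/A_\rho$, and
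$$A_\rho=\pm x^{-\rho}\prod_{\alpha>0}(1-x^\alpha).$$
The multiplicity of $V_\nu$ in $V_\lambda\otimes V_\mu$ is the coefficient of $x^{\nu+\rho}$ in $A_{\lambda+\rho}A_{\mu+\rho}/A_\rho$. Up to sign, the two multiplicities in the theorem are therefore the constant terms of
$$\frac{x^{\rho-\mu}A_{\lambda+\rho}}{\prod_{\alpha>0}(1-x^\alpha)}\qquad\text{and}\qquad\frac{x^{-\nu}A_{\lambda+\rho}A_{\mu+\rho}}{\prod_{\alpha>0}(1-x^\alpha)}.$$
Both quotients are finite sums of monomials, so the domain of expansion is irrelevant. The denominator is that of (3.3.1), with the following data.

| $\mathfrak g$ | $\kappa$ | $q(x)$ | $A_\gamma$ |
|---|---|---|---|
| $\mathfrak{gl}_n$ | $0$ | $1$ | $\det(x_i^{\gamma_a})$ |
| $\mathfrak{so}_{2n+1}$ | $1$ | $1-x$ | $\det(x_i^{\gamma_a}-x_i^{-\gamma_a})$ |
| $\mathfrak{sp}_{2n}$ | $1$ | $1-x^2$ | $\det(x_i^{\gamma_a}-x_i^{-\gamma_a})$ |
| $\mathfrak{so}_{2n}$ | $1$ | $1$ | $\frac12\det(x_i^{\gamma_a}+x_i^{-\gamma_a})+\frac12\det(x_i^{\gamma_a}-x_i^{-\gamma_a})$ |

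The coordinates of $\rho$, and those of any weight, lie either all in $\mathbb Z$ or all in $\frac12+\mathbb Z$. The multiplicities vanish unless $\lambda-\mu\in\mathbb Z^n$ and $\lambda+\mu-\nu\in\mathbb Z^n$, respectively. In the remaining cases the integrality condition of Proposition 3.3 holds, and we apply the proposition at most four times. ∎

## 4. Lower bounds

The Exponential Time Hypothesis implies that the subset sum problem for $n$ integers with $O(n)$ bits cannot be solved in $2^{o(n)}$ time. This follows from the sparsification lemma [I+01] and the standard reduction from 3-SAT, which uses two integers for each variable and for each clause.

*Proof of Theorem 1.5.* Let $a_1,\dots,a_n$ be positive integers, let $W=1+\sum_ja_j$, and let $0<b<W$ be the target sum. We set $c_j=W+a_j-1$ and $N=\sum_jc_j$. Let $N_k$ be the number of $2\times n$ tables with column sums $c$ and first row sum $k$. Then
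$$(1-z)^n\sum_kN_kz^k=\prod_{j=1}^n\bigl(1-z^{W+a_j}\bigr).$$
The coefficient of $z^{sW+b}$ on the right is $(-1)^s$ times the number of $s$-element subsets of the $a_j$ with sum $b$. Hence $O(n^2)$ of the differences $N_k-N_{k-1}$ suffice to solve the subset sum problem.

By the Jacobi–Trudi identity, $N_k-N_{k-1}=K_{(N-k,k),c}$ for $0\le k\le N/2$. The remaining differences are obtained from the symmetry $N_k=N_{N-k}$. Next, let $\theta=2N(n-1,\dots,1,0)$ and let $\lambda$ be a partition of $N$. The sum of $\theta$ and any weight of $V_\lambda$ is dominant, so $K_{\lambda c}$ equals the multiplicity of $V_{\theta+c}$ in $V_\lambda\otimes V_\theta$. This proves Part (1).

For Part (2), we place $c_1,\dots,c_n$, padded with zeros, in a square array of order $\lceil\sqrt n\rceil$. We use its entries as upper bounds and its row and column sums as margins. Then we add one row and one column, each with sum $N-k$. Their common cell has bound $0$, and their other cells have bound $N$. A table is now determined by its restriction to the original array, and this restriction is any filling that respects the bounds and has total $k$. Thus there are exactly $N_k$ tables. ∎

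## 5. The approximation scheme for smooth margins

In this section we prove Theorem 1.7. The letters $\gamma$ and $\Gamma$ denote small and large positive constants, which depend only on $\delta$ and may change from line to line. By Theorem 1.2, we may assume that $n$ exceeds any given constant. Decreasing $\delta$ if necessary, we may also assume that $\tau$ is a known rational number.

**(5.1) The integral.** Let
$$F_{ij}(s)=\frac{e^{-\mathbf i\zeta_{ij}s/\tau}}{1+\zeta_{ij}-\zeta_{ij}e^{\mathbf is/\tau}}\quad\text{and}\quad F(\theta,\varphi)=\prod_{i,j}F_{ij}(\theta_i+\varphi_j).$$
The function $F$ is defined on the torus $\mathbb T=(\mathbb R/2\pi\tau\mathbb Z)^{m+n}$. It is invariant under the *shifts* $\theta_i\mapsto\theta_i+\alpha$, $\varphi_j\mapsto\varphi_j-\alpha$. By Cauchy's formula, as in [BH12],
$$\#(r,c)=e^{g(Z)}(2\pi\tau)^{-m-n}K,\quad\text{where}\quad K=\int_{\mathbb T}F.$$
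Let
$$\psi=\frac1{2\tau^2}\sum_{i,j}\zeta_{ij}(1+\zeta_{ij})(\theta_i+\varphi_j)^2.$$
The asymptotic formula of [BH12] is a Gaussian term times a correction factor that lies between two positive constants depending on $\delta$. We need only the resulting lower bound, which in our notation reads
$$K\ \ge\ \gamma\cdot2\pi\tau\int_{\mathbb R^{m+n}\cap\{\varphi_n=0\}}e^{-\psi}.\tag{5.1.1}$$

We write $|F|=e^{-H}$, where $H=\sum_{i,j}H_{ij}(\theta_i+\varphi_j)$ and
$$H_{ij}(s)=\tfrac12\ln\bigl(1+2\zeta_{ij}(1+\zeta_{ij})(1-\cos(s/\tau))\bigr).$$
Let $\|s\|$ be the distance from $s$ to $2\pi\tau\mathbb Z$, and let $h(s)=\ln(1+\|s\|^2)$. Since $\delta^2\le\zeta_{ij}(1+\zeta_{ij})/\tau^2\le1+1/\delta$, we have $\gamma h\le H_{ij}\le\Gamma h$. Also, $h(s+s')\le2h(s)+2h(s')$.

**(5.2) Lemma.** *Fix a constant $\sigma=\sigma(\delta)>0$, and consider the probability measure on $\mathbb T$ with density proportional to $|F|$. With probability at least $1-e^{-\gamma n}$, we have $\|\theta_i+\varphi_j\|\le\sigma$ for all $i,j$.*

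*Proof.* We first bound $H$, integrating over the subtorus $\varphi_n=0$. A cube of side $1/n$ at the origin shows that $\int e^{-H}\ge e^{-\Gamma n\ln n}$.

A uniformly random spanning tree of the complete bipartite graph on the rows and columns contains each edge with probability $p=(m+n-1)/mn$. By Jensen's inequality, $e^{-H/2}$ is at most the average over the trees of $\prod e^{-H_{ij}/2p}$, where the product is over the edges of the tree. The sums $\theta_i+\varphi_j$ along the edges of a tree are measure preserving coordinates on the subtorus, and $\int e^{-H_{ij}(s)/2p}\,ds\le1$ for large $n$. Hence $\int e^{-H/2}\le1$.

It follows that $H\le\Gamma n\ln n$ with probability at least $1-e^{-n}$. In this event, $\|\theta_i+\varphi_j\|\le\sigma/5$ for some pair $i,j$. Also, the vector $\varphi$ is *aligned*, by which we mean that $\sum_jh(\alpha+\varphi_j)\le\Gamma\ln n$ for some $\alpha$. Likewise, $\theta$ is aligned.

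Let us condition on an aligned $\varphi$ and fix such an $\alpha$. At least $n/2$ indices $j$ satisfy $\|\alpha+\varphi_j\|\le\sigma/10$. The conditional density of $\theta_i$ is proportional to $\exp\{-\sum_jH_{ij}(\theta_i+\varphi_j)\}$. Writing $s=\|\theta_i-\alpha\|$, we see that this expression is at least $n^{-\Gamma}$ for $s\le1/n$, and at most $(1+s^2/4)^{-\gamma n}$ for $s\ge\sigma/5$. Thus $s\ge\sigma/5$ with conditional probability at most $e^{-\gamma n}$.

Therefore, outside an event of probability $e^{-\gamma n}$, all the $\theta_i$ lie within $2\sigma/5$ of each other. The same holds for the $\varphi_j$, and the triangle inequality completes the proof. ∎

**(5.3) Reduction to a cube.** Let $\sigma=\sigma(\delta)>0$ be sufficiently small, let $Q=[-\sigma,\sigma]^{m+n}$, and let $\Theta=\sum_i\theta_i$. We define
$$J=\int_QFe^{-\Theta^2},\qquad J^*=\int_Q|F|e^{-\Theta^2},\qquad\beta=\frac{\sqrt\pi}{2\pi\tau m}.$$
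We claim that
$$|J-\beta K|\le e^{-\gamma n}\beta K\quad\text{and}\quad J^*\le\Gamma\beta K.\tag{5.3.1}$$

Let $w$ be the average over all shifts of the function $\mathbf 1_Qe^{-\Theta^2}$ on $\mathbb T$. Then $J=\int_{\mathbb T}Fw$ and $J^*=\int_{\mathbb T}|F|w$. An orbit meets $Q$ in an arc, along which $\Theta$ has slope $m$, so $0\le w\le\beta$. If $\|\theta_i+\varphi_j\|\le\sigma/8$ for all $i,j$, then the orbit contains a point of $Q/2$ with $\Theta=0$, and so $w\ge(1-e^{-\gamma n})\beta$. By Lemma 5.2,
$$|J-\beta K|\le e^{-\gamma n}\beta\int_{\mathbb T}|F|\le2e^{-\gamma n}J^*.$$

It remains to bound $J^*$. For $0\le s\le1$, let
$$\Phi_s=(1-s)\psi+sH+\Theta^2,$$
and let $\nu_s$ be the probability measure on $Q$ with density proportional to $e^{-\Phi_s}$. For small $\sigma$, we have $H_{ij}''\ge\gamma$ on $[-2\sigma,2\sigma]$. We also have
$$\sum_{i,j}(\theta_i+\varphi_j)^2+\Theta^2\ \ge\ \gamma n\,\bigl(|\theta|^2+|\varphi|^2\bigr).$$
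Hence the Hessian of $\Phi_s$ is at least $\gamma n$ times the identity. By the concentration inequality for strongly log-concave measures, see [Le01], every real $1$-Lipschitz function $f$ satisfies
$$\nu_s\bigl\{|f-\mathbf Ef|>y\bigr\}\le2e^{-\gamma ny^2}.\tag{5.3.2}$$
The measure $\nu_s$ is symmetric about the origin, so $\mathbf E(\theta_i+\varphi_j)^4\le\Gamma n^{-2}$. Therefore
$$\Bigl|\frac d{ds}\ln\int_Qe^{-\Phi_s}\Bigr|\le\mathbf E|H-\psi|\le\Gamma\sum_{i,j}\mathbf E(\theta_i+\varphi_j)^4\le\Gamma .$$
We conclude that
$$J^*\le\Gamma\int_{\mathbb R^{m+n}}e^{-\Phi_0}=\Gamma\,\frac{\sqrt\pi}m\int_{\{\varphi_n=0\}}e^{-\psi}.$$
Together with (5.1.1), this proves (5.3.1).

**(5.4) A low rank approximation.** The optimality conditions for $Z$ give numbers $a_i,b_j$ with $a_i+b_j=\tau\ln(1+1/\zeta_{ij})$. We normalize them so that $\min a_i=\min b_j$. Then they all lie in an interval $Y\subset(0,\infty)$ which depends only on $\delta$.

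Let $T_k$ be the Chebyshev polynomials of $Y$. For $\rho>1$, let $E_\rho$ be the closed Bernstein ellipse of $Y$ with parameter $\rho$, on which $|T_k|\le\rho^k$. We fix $\rho=\rho(\delta)>1$ so that $E_\rho$ lies in the open right half-plane. The function
$$L(u,v)=-\ln\bigl(\tau(1-e^{-(u+v)/\tau})\bigr)$$
is holomorphic and bounded by $\Gamma$ on $E_\rho\times E_\rho$. Hence
$$L(u,v)=\sum_{k,l\ge0}c_{kl}T_k(u)T_l(v),\quad\text{where}\quad|c_{kl}|\le\Gamma\rho^{-k-l}.$$
We introduce the polynomials
$$U_k=\sum_i\bigl(T_k(a_i-\mathbf i\theta_i)-T_k(a_i)\bigr)\quad\text{and}\quad V_l=\sum_j\bigl(T_l(b_j-\mathbf i\varphi_j)-T_l(b_j)\bigr).$$
We have
$$F_{ij}(\theta_i+\varphi_j)=e^{-\mathbf i\zeta_{ij}(\theta_i+\varphi_j)/\tau}\exp\bigl\{L(a_i-\mathbf i\theta_i,\ b_j-\mathbf i\varphi_j)-L(a_i,b_j)\bigr\}.$$
Consequently, on $Q$,
$$F=\prod_iA_i(\theta_i)\prod_jB_j(\varphi_j)\ \exp\Bigl\{\sum_{k,l\ge1}c_{kl}U_kV_l\Bigr\},\tag{5.4.1}$$
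where $A_i=\prod_jF_{ij}$ and $B_j=\prod_iF_{ij}$.

We take $\sigma$ so small that $Y+\mathbf i[-\sigma,\sigma]\subset E_{\rho^{1/4}}$. By Cauchy's estimates, $T_k$, $T_k'$ and $T_k''$ are bounded on this rectangle by $\Gamma\rho^{k/3}$. Thus $\tilde U_k=\rho^{-k/3}U_k$ is $\Gamma\sqrt n$-Lipschitz on $Q$. Since $\nu_1$ is symmetric, the mean of $\tilde U_k$ with respect to $\nu_1$ has absolute value at most $\Gamma\sum_i\mathbf E\theta_i^2\le\Gamma$. By (5.3.2), there is a constant $\gamma_0>0$ such that
$$\mathbf E\exp\{\gamma_0|\tilde U_k|^2\}\le2\quad\text{for all }k.$$
The same holds for $\tilde V_l=\rho^{-l/3}V_l$.

For a constant $k_0$, we define
$$J(z)=\int_QFe^{-\Theta^2}\exp\Bigl\{\sum_{k,l\ge1,\ k+l>k_0}(z^{k+l}-1)\,c_{kl}U_kV_l\Bigr\},\qquad|z|\le\rho^{1/3}.$$
This function is holomorphic, and $J(1)=J$. The sum in braces has absolute value at most
$$\Gamma\sum_{k+l>k_0}\rho^{-(k+l)/3}\bigl(|\tilde U_k|^2+|\tilde V_l|^2\bigr).$$
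We choose $k_0=k_0(\delta)$ so that the coefficients here add up to at most $\gamma_0$. Then $|J(z)|\le2J^*$ by Jensen's inequality. Let $J_D$ be the sum of the Taylor coefficients of $J(z)$ at $0$ up to degree $D$. By Cauchy's estimates and (5.3.1),
$$|J_D-\beta K|\le\bigl(\Gamma\rho^{-D/3}+e^{-\gamma n}\bigr)\beta K.\tag{5.4.2}$$

*Proof of Theorem 1.7.* Let $\gamma$ be the constant in (5.4.2). If $\epsilon<4e^{-\gamma n}$, then $2^{O(m+n)}$ is polynomial in $1/\epsilon$, and we compute $\#(r,c)$ exactly by Theorem 1.2. Otherwise, it suffices to approximate $J_D$ for some $D=O(\ln(2/\epsilon))=O(n)$. Since $\beta K\ge\gamma J^*\ge e^{-\Gamma n\ln n}$, an absolute error of $e^{-n^2}$ is admissible.

By (5.4.1),
$$J_D=\int_Q\prod_iA_i(\theta_i)\prod_jB_j(\varphi_j)\ e^{G}P.$$
Here $G$ is a quadratic form in the $U_k,V_k$ with $k\le k_0$; note that $\Theta$ is a constant multiple of $U_1$. The factor $P$ is an explicit polynomial of weighted degree at most $D$, where $U_k$ and $V_k$ have weight $k$. On $Q$ we have
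$$|A_i|\le1,\quad|B_j|\le1,\quad|G|\le\Gamma n^2\quad\text{and}\quad|P|\le e^{\Gamma n^2}.$$
Hence we may replace $e^G$ by the sum of the first $O(n^2)$ terms of its Taylor series.

The monomials $U^\alpha V^{\alpha'}$ that now occur have degree $O(n^2)$ in the variables of index at most $k_0$, and weighted degree at most $D$ in the others. The set of all such monomials is closed under taking divisors and has $n^{O(1)}e^{O(\sqrt D)}$ elements.

The integral of each monomial splits into an integral over $\theta$ and an integral over $\varphi$. The first is $\alpha!$ times the coefficient of $y^\alpha$ in the formal power series
$$\prod_{i=1}^m\int_{-\sigma}^{\sigma}A_i(\theta)\exp\Bigl\{\sum_ky_k\bigl(T_k(a_i-\mathbf i\theta)-T_k(a_i)\bigr)\Bigr\}\,d\theta,$$
and the second is analogous. We multiply the factors one at a time, discarding the monomials outside our set. This takes polynomially many operations.

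All numbers in this computation are bounded by $\exp\{n^{O(1)}\}$, so polynomially many bits of precision suffice. The typical matrix is found to this precision by convex programming, cf. [BH12]. The numbers $c_{kl}$ and the coefficients of the factors are integrals in at most two variables. Their integrands are explicit functions, holomorphic and bounded by $\exp\{n^{O(1)}\}$ in a fixed neighborhood of the domain of integration. We compute these integrals in polynomial time by cutting the domain into $O(1)$ pieces and integrating Taylor expansions. Finally, we output
$$e^{g(Z)}(2\pi\tau)^{-m-n}\beta^{-1}\operatorname{Re}J_D.\qquad\blacksquare$$

## References

[B+04] W. Baldoni-Silva, J.A. De Loera and M. Vergne, *Counting integer flows in networks*, Found. Comput. Math. **4** (2004), 277–314.

[B+06] M.W. Baldoni, M. Beck, C. Cochet and M. Vergne, *Volume computation for polytopes and partition functions for classical root systems*, Discrete Comput. Geom. **35** (2006), 551–595.

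[Ba94] A. Barvinok, *A polynomial time algorithm for counting integral points in polyhedra when the dimension is fixed*, Math. Oper. Res. **19** (1994), 769–779.

[Ba05] A. Barvinok, *Low rank approximations of symmetric polynomials and asymptotic counting of contingency tables*, arXiv preprint (March 2005).

[BH12] A. Barvinok and J.A. Hartigan, *An asymptotic formula for the number of non-negative integer matrices with prescribed row and column sums*, Trans. Amer. Math. Soc. **364** (2012), 4323–4368.

[BP03] M. Beck and D. Pixton, *The Ehrhart polynomial of the Birkhoff polytope*, Discrete Comput. Geom. **30** (2003), 623–637.

[BV09] A. Boysal and M. Vergne, *Paradan's wall crossing formula for partition functions and Khovanskii–Pukhlikov differential operator*, Ann. Inst. Fourier **59** (2009), 1715–1752.

[CL26] X. Chen and K. Liu, *An FPRAS for counting common bases of two matroids*, arXiv:2610.06724 (2026).

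[Co05] C. Cochet, *Vector partition function and representation theory*, Proceedings of FPSAC (2005).

[DM06] J.A. De Loera and T.B. McAllister, *On the computation of Clebsch–Gordan coefficients and the dilation effect*, Experiment. Math. **15** (2006), 7–19.

[DS03] J.A. De Loera and B. Sturmfels, *Algebraic unimodular counting*, Math. Program., Ser. B **96** (2003), 183–203.

[D+97] M. Dyer, R. Kannan and J. Mount, *Sampling contingency tables*, Random Structures Algorithms **10** (1997), 487–506.

[FH91] W. Fulton and J. Harris, *Representation Theory. A First Course*, Springer, New York, 1991.

[G+11] P. Gopalan, A. Klivans, R. Meka, D. Štefankovič, S. Vempala and E. Vigoda, *An FPTAS for #Knapsack and related counting problems*, Proceedings of FOCS (2011), 817–826.

[G+22] J. Gross, D. Joyce and Y. Tanaka, *Universal structures in $\mathbb C$-linear enumerative invariant theories*, SIGMA **18** (2022), Paper 068.

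[I+01] R. Impagliazzo, R. Paturi and F. Zane, *Which problems have strongly exponential complexity?*, J. Comput. System Sci. **63** (2001), 512–530.

[LM26] J. Leake and M. Mohammadi Yekta, *Log-concavity and approximate counting for totally unimodular polytopes*, arXiv:2609.39917 (2026).

[Le01] M. Ledoux, *The Concentration of Measure Phenomenon*, Amer. Math. Soc., Providence, RI, 2001.

[Na06] H. Narayanan, *On the complexity of computing Kostka numbers and Littlewood–Richardson coefficients*, J. Algebraic Combin. **24** (2006), 347–354.

[Op26] OpenAI, *An FPRAS for cell-bounded contingency tables*, preprint, github.com/openai/math (September 2026).
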